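# Power-law growth of Sobolev norms for nonlinear Schrödinger equations on the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a nonlinear Schrödinger equation on the circle, with a polynomial nonlinearity and with neither potential nor forcing, can have solutions whose Sobolev norms grow like a power of time. For every large even $n$ and every $1<s<2$, the equation $iu_t+u_{xx}=(|u|^2-1)^nu$ has a solution with $\|u(t)\|_{H^s}\asymp t^{(s-1)/(n-1)}$ for all $t\ge1$. Thus the polynomial upper bounds of Bourgain and Staffilani for this class of equations cannot be replaced by subpolynomial ones.

The solutions start arbitrarily close to a plane wave. They converge to it uniformly, up to a phase, while all their kinetic energy goes to infinite frequency.

## Introduction

A solution of a dispersive equation on a compact domain undergoes a *cascade* if its energy moves to ever higher frequencies. Above the energy space, this shows as growth of the Sobolev norms. Bourgain [B3] asked whether the Sobolev norms of a solution of a periodic nonlinear Schrödinger equation can be unbounded, and how fast they can grow.

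We study the question of speed in dimension one, for the equations
$$
i\partial_tu+\partial_x^2u=f(|u|^2)u,\qquad x\in\mathbb T=\mathbb R/2\pi\mathbb Z. \tag{$*$}
$$
When $f\ge0$ is a polynomial, the mass and the energy bound the $H^1$ norm, and $(*)$ is globally well posed in $H^s$ for $s\geq1$. Bourgain [B2] and Staffilani [St] proved that the higher norms grow at most polynomially; see [So, CKO] for later bounds. Such bounds have been expected to be far from sharp. Bourgain conjectured that the growth is subpolynomial,
$$
\|u(t)\|_{H^s}\le C_\eta\, t^\eta\qquad\text{for all }\eta>0,\ t\geq 1. \tag{$**$}
$$
The conjecture is usually quoted for the cubic equation on $\mathbb T^2$, see [GK, H]. On the circle the cubic equation is integrable, so the question concerns the other nonlinearities.

Most lower bounds are two-dimensional. Colliander, Keel, Staffilani, Takaoka and Tao [CKSTT] obtained arbitrarily large finite growth on $\mathbb T^2$. Their result was quantified in [GK] and extended to other nonlinearities in [GHP]. Unbounded orbits were found by Hani [H] for truncations of the cubic nonlinearity, and by Hani, Pausader, Tzvetkov and Visciglia [HPTV] on $\mathbb R\times\mathbb T^2$. Very recently, X. Chen [C1] constructed infinite cascades for the defocusing cubic equation on $\mathbb T^2$ itself.

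On the circle all four-wave resonances are trivial. Bounded exchanges of energy for the quintic equation were found in [GT]. Large or unbounded growth has been obtained after changing the equation: with spectrally modified Laplacians or specially designed nonlinearities [B1, B2], for the Szegő equation [GG], for the half-wave equation [C2], and for a quasilinear fractional equation [MM]. To our knowledge, no solution of an equation $(*)$ with $f\ge0$ was known to violate $(**)$.

The purpose of this paper is to construct such solutions and to determine their exact rate of growth. The method comes from Fayad's construction of Lyapunov unstable elliptic equilibria [F].

## 1. Power-law growth and unstable plane waves. General statements

### 1.1. Power-law growth

**Theorem A.** *There is $n_0$ such that, for every even $n\ge n_0$ and every $s\in(1,2)$, the equation*
$$
i\partial_tu+\partial_x^2u=(|u|^2-1)^nu,\qquad x\in\mathbb T,
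$$
*has a solution $u\in C(\mathbb R,H^s)$ satisfying*
$$
C^{-1}t^{\frac{s-1}{n-1}}\le\|u(t)\|_{H^s}\le C\,t^{\frac{s-1}{n-1}}\qquad\text{for all }t\ge1 .
$$

Hence $(**)$ fails in the class $(*)$ with $f\geq0$ polynomial. The solution is also a solution on every $\mathbb T^d$, as a function of one variable.

We obtain neither $C^\infty$ data nor a result for the pure powers $f(y)=y^p$. We have not tried to make $n_0$ small.

### 1.2. Unstable plane waves

The construction uses only the germ of $f$ at one point. Suppose that $f$ is real analytic near some $\rho>0$ and that
$$
f(y)=f(\rho)+c\,(y-\rho)^n+O(|y-\rho|^{n+1}),\qquad c\ne0. \tag{$\mathcal D$}
$$
We give $\mathbb T$ measure one and write $\langle u\rangle$ for the mean of $u$.

**Theorem B.** *Assume $(\mathcal D)$ with $n\ge n_0$ even, and let $s\in(1,2)$. For every small $\varepsilon>0$ there is a solution $u\in C([0,\infty),H^s)$ of $(*)$, with $\|u\|_{L^2}^2=\rho$, such that for $0<\sigma\le s$ and $t\ge0$*
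$$
\|u(t)-\langle u(t)\rangle\|_{H^\sigma}\asymp\varepsilon\,(1+\varepsilon^{n-1}t)^{\frac{\sigma-1}{n-1}} .
$$
*The implied constants do not depend on $t$ or $\varepsilon$.*

Theorem A is the case $f(y)=(y-1)^n$. Taking successively $\sigma=s$, $\sigma=3/4$ and $\sigma=1$ gives the following.

**Corollary.** *Under the same assumptions, the plane wave $\sqrt\rho\,e^{-itf(\rho)}$ is orbitally unstable in $H^s$. Each of its $H^s$-neighborhoods contains the datum of a solution such that $u(t)-\langle u(t)\rangle\to0$ uniformly, and whose forward orbit is not precompact in $H^1$.*

### 1.3. About the cascade mechanism

In [F], one conserved action is used as a parameter that brings the frequencies of an elliptic equilibrium into exact resonance. A resonant monomial then has an invariant line through the equilibrium, along which orbits move by a power law. Infinitely many such monomials are present. A second action serves as a coupling constant that lets only one of them act at a given scale.

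Here the equilibrium is the plane wave, and the first parameter is the mass $\rho$. The frequencies are $\sqrt{k^4+2\rho f'(\rho)k^2}$, so they are all integers under $(\mathcal D)$. The resonant monomials that we use describe the merging of $n$ waves into one:
$$
2\times k_{j-1}\ +\ 8\times k_{j-2}\ +\ p_{j,1}+\dots+p_{j,n-10}\ \longrightarrow\ k_j .
$$
The *carriers* $k_j$, of size $2^j$, hold the energy. The *reservoirs* $p_{j,i}$, of size about $2^{j/2}$, are present in the initial datum and are consumed. Their amplitudes play the role of the coupling constant. Their frequencies give enough arithmetic freedom to exclude all other resonances.

Two features are new compared with [F]. The monomials cannot be added by hand, so they must be found inside a given local nonlinearity. Also, a single orbit must run through all of them, which requires an approximation valid for infinite time.

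Some other ingredients are borrowed. The elimination of the zero mode is as in [FGL]. The reduction to a set of frequencies closed under resonances follows [CKSTT]. The reduced system resembles the dyadic models of fluid mechanics [KP]. Correcting an approximate solution by integration from the final time is classical, see for instance [Me].

## 2. Normal form at a degenerate plane wave

After rescaling $u$ and changing its phase, we may assume $\rho=1$ and $f(1)=0$. We identify functions with their sequences of Fourier coefficients, and write $|\cdot|_p$ for the $\ell^p$ norm.

**Eliminating the zero mode.** For $w$ of mean zero, put $m=(1-\langle|w|^2\rangle)^{1/2}$ and $V=f(|m+w|^2)(m+w)$. Suppose that
$$
i\partial_tw+\partial_x^2w=V-\langle V\rangle-\frac{\operatorname{Re}\langle V\rangle}{m}\,w. \tag{1}
$$
Since $(m+\bar w)V$ is real, (1) gives $\dot m=\operatorname{Im}\langle V\rangle$. Therefore $u=e^{i\theta}(m+w)$, with $\dot\theta=-\operatorname{Re}\langle V\rangle/m$, solves $(*)$ and has mass one.

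**Remainders.** Put $z^*_k=\max(|z_k|,|z_{-k}|)$. We denote by $\mathcal O_q$ the class of series $\sum_{d\ge q}T_d(t;z,\dots,z)$, where $T_d$ is $\mathbb R$-multilinear, has coefficients continuous in $t$, and satisfies
$$
|T_d(t;z_1,\dots,z_d)_k|\le C^d\,(z_1^**\dots*z_d^*)_k .
$$
By the method of majorants, these classes are stable under products, conjugation, taking the mean, the flow $e^{it\partial_x^2}$, substitution and Neumann series.

For $N\ge1$ let
$$
W_N(k)=\max(1,|k|/N)^s,\qquad \|z\|_N=|W_Nz|_2 .
$$
This norm is equivalent to that of $H^s$. Let $[z]_N$ be the sum of $|z|_1$ and of the operator norm of convolution by $z^*$ for $\|\cdot\|_N$. The weight $W_N(k+l)$ is bounded both by $4W_N(k)W_N(l)$ and by $4(W_N(k)+W_N(l))$. Young's inequality and the bound $|z|_1\le CN^{1/2}\|z\|_N$ then give
$$
[z]_N\le C|W_Nz|_1,\qquad [z]_N\le CN^{1/2}\|z\|_N . \tag{2}
$$
For $T_d$ as above,
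$$
\|T_d(t;z_1,\dots,z_d)\|_N\le 2C^d\,[z_1]_N\cdots[z_{d-1}]_N\,\|z_d\|_N, \tag{3}
$$
and any argument can play the role of $z_d$. All constants are independent of $N$.

**Resonant and non-resonant terms.** A family $(\iota_a,l_a)_{0\le a\le n}$ of signs $\iota_a$ and nonzero integers $l_a$ is a *resonance* if
$$
\sum\iota_al_a=\sum\iota_al_a^2=0 .
$$
With $z^+=z$ and $z^-=\bar z$, define
$$
\mathcal N(z)_k=-i\,\frac{2!\,8!}{n!}\sum z_{l_1}^{\iota_1}\cdots z_{l_n}^{\iota_n},
$$
where the sum runs over the resonances with $(\iota_0,l_0)=(-,k)$.

**Lemma 1.** *There are $\gamma\in\mathbb R\setminus\{0\}$, $Y\in\mathcal O_n$ and $\mathcal R\in\mathcal O_{n+1}$, with $Y$ and $\mathcal R$ of mean zero, having the following property. Let $z\in C^1([0,\infty),H^s)$ have mean zero and solve*
$$
\dot z=\mathcal N(z)+\varepsilon^{-n}\mathcal R(\varepsilon^{1-n}t,\varepsilon z). \tag{4}
$$
*Suppose that $\varepsilon[z(t)]_{N(t)}$ is uniformly small for some continuous $N(t)\geq1$. Then*
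$$
w(t)=e^{it\partial_x^2}\big(\gamma\varepsilon z+Y(t,\varepsilon z)\big),\qquad z=z(\varepsilon^{n-1}t),
$$
*solves (1).*

*Proof.* Modulo $\mathcal O_{n+1}$, the right side of (1) is $c(w+\bar w)^n$ minus its mean. Hence, for $v=e^{-it\partial_x^2}w$, equation (1) reads $\dot v=X(t,v)+\mathcal O_{n+1}$. Here $X$ is homogeneous of degree $n$ and $2\pi$-periodic in $t$, and its time average is $\bar X=c'\mathcal N$ with $c'=c\,n!/(2!\,8!)$.

Let $Y_0(t,v)=\int_0^t(X(t',v)-\bar X(v))\,dt'$. It is periodic, so it belongs to $\mathcal O_n$. Substituting $v=\tilde v+Y_0(t,\tilde v)$ gives
$$
(I+DY_0)\dot{\tilde v}=\bar X(\tilde v)+\mathcal O_{n+1},
$$
that is, $\dot{\tilde v}=c'\mathcal N(\tilde v)+\mathcal O_{n+1}$. As $n-1$ is odd, there is a real $\gamma$ with $c'\gamma^{n-1}=1$. Finally put $\tilde v(t)=\gamma\varepsilon z(\varepsilon^{n-1}t)$. $\square$

## 3. The explicit cascade

From now on $n\ge100$ is even and $r=n-10$. We use a set of frequencies
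$$
\Lambda=\{k_j: j\ge-2\}\cup\{p_{j,i}: j\ge0,\ 1\le i\le r\},
$$
and we call $j$ the *generation* of $k_j$ and of $p_{j,i}$. For a finitely supported $\nu=\sum\nu_ke_k\in\mathbb Z^\Lambda$, put
$$
P(\nu)=\sum\nu_kk,\qquad E(\nu)=\sum\nu_kk^2 .
$$
Let $\Gamma$ be the group generated by the vectors
$$
R_j=2e_{k_{j-1}}+8e_{k_{j-2}}+\sum_{i=1}^re_{p_{j,i}}-e_{k_j},\qquad j\ge0 .
$$
Note that $|R_j|_1=n+1$.

**Proposition 1.** *There are distinct nonzero integers $k_j,p_{j,i}$ with the following properties, where the constants depend on $n$.*

1. *$|k_j|\asymp2^j$ and $2^{j/4}\le|p_{j,i}|\le C2^{j/2}(j+1)^C$.*
2. *$P(R_j)=E(R_j)=0$ for all $j\geq0$.*
3. *If $|\nu|_1\le n+1$ and $P(\nu)=0$, then $\nu\in\Gamma$.*
4. *If $|\nu|_1\le n+1$, $P(\nu)=l+l'$ and $E(\nu)=l^2+l'^2$ with $l,l'\in\mathbb Z$, then $l,l'\in\Lambda\cup\{0\}$.*

The proof is given in Section 6. On sequences supported in $\Lambda$ we use the coordinates
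$$
h_j=z_{k_j},\qquad q_{j,1}=-\sqrt{-1}\,z_{p_{j,1}},\qquad q_{j,i}=z_{p_{j,i}}\quad(i\ge2),
$$
and we put $Z_j=\bar h_jh_{j-1}^2h_{j-2}^8\prod_iq_{j,i}$.

**Lemma 2.** *Let $z\in\ell^1$ be supported in $\Lambda$.*

*(i) The sequence $\mathcal N(z)$ is supported in $\Lambda$. In the above coordinates, $\dot z=\mathcal N(z)$ reads*
$$
\dot h_j=\partial_{\bar h_j}\mathcal K,\qquad\dot q_{j,i}=\partial_{\bar q_{j,i}}\mathcal K,\qquad\mathcal K=\sum_{j\ge0}(Z_j-\bar Z_j). \tag{5}
$$

*(ii) The differential $D\mathcal N(z)$ preserves both the sequences supported in $\Lambda$ and those supported outside $\Lambda\cup\{0\}$. On the latter it is $\mathbb C$-linear and skew-Hermitian. Its $(k,l)$ entry is bounded by $C(z^*)^{*(n-1)}_{k-l}$, where the exponent denotes a convolution power.*

*Proof.* By property 4 with $l'=0$, no resonance has exactly one frequency outside $\Lambda$. This gives both statements on supports.

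Suppose that a resonance lies in $\Lambda$. Then $\nu=\sum\iota_ae_{l_a}$ belongs to $\Gamma$, and $\nu\neq0$ because $n+1$ is odd. Since $|\sum c_jR_j|_1\ge r\sum|c_j|$ and $2r>n+1$, we have $\nu=\pm R_j$. No cancellation occurs in the sum defining $\nu$, because $|R_j|_1=n+1$. Counting the orderings gives (5).

If exactly two frequencies of a resonance lie outside $\Lambda$, they have opposite signs, by property 4. This gives the $\mathbb C$-linearity. Reversing all the signs shows that the matrix is $-i$ times a Hermitian matrix. The bound on the entries is immediate. $\square$

System (5) preserves the real sequences for which $q_{j,i}=q_j$ is independent of $i$. With $G_j=h_jh_{j-1}^2h_{j-2}^8$ and the convention $q_{-1}=q_{-2}=0$, it becomes
$$
\begin{aligned}
\dot q_j&=-G_j\,q_j^{r-1},\\
\dot h_j&=h_{j-1}^2h_{j-2}^8q_j^r-2h_{j+1}h_jh_{j-1}^8q_{j+1}^r-8h_{j+2}h_{j+1}^2h_j^7q_{j+2}^r .
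\end{aligned} \tag{6}
$$
Let $b(t)$ be the solution with the data
$$
h_{-2}=\sqrt8,\qquad h_{-1}=2,\qquad h_j=0,\quad q_j=2^{-j}\quad(j\ge0).
$$
Its natural scales are
$$
\ell(t)=\min\big(1,t^{-\frac1{n-1}}\big),\qquad\ell_j(t)=\min(2^{-j},\ell(t)),\qquad T_j=2^{j(n-1)} .
$$

**Theorem 1.** *Let $n\ge n_0$ be even and let $1<s<2$. For every small $\varepsilon>0$, equation (1) has a solution $w\in C([0,\infty),H^s)$ such that, for $0\le\sigma\le s$ and $t\geq0$,*
$$
\big\|w(t)-\gamma\varepsilon\,e^{it\partial_x^2}b(\varepsilon^{n-1}t)\big\|_{H^\sigma}\le C\varepsilon^2\,\ell(\varepsilon^{n-1}t)^{\frac32-\sigma}.
$$

Theorem B follows at once from Theorem 1 and the estimates (10) below.

## 4. The cascade in the resonant system

We often use the elementary bounds
$$
t\,\ell(t)^{n-1}\le1,\qquad\int_0^t\ell_j^\beta\le2t\,\ell_j(t)^\beta\ \ (\beta\le12),\qquad\int_t^\infty\ell^{\beta+n-1}\le C_{n,\beta}\,\ell(t)^\beta\ \ (\beta>0). \tag{7}
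$$
In Proposition 2 and Lemma 3 the dependence of the constants matters. There, $C$ is absolute, $C_K$ depends only on $K$, and $C_n$ may also depend on $n$.

**Proposition 2.** *For every $K\ge1$ there is $K'\ge1$ such that the following holds for all large even $n$. Put $\tau_j=K'T_j/\sqrt r$ for $j\ge0$, and $\tau_{-1}=\tau_{-2}=0$. The solution $b$ exists for all $t\ge0$, each $q_j$ is nonincreasing, and:*

*(a) $0\le h_j\le4\ell_j$ for $j\ge-2$, and $0.99\,\ell_j\le q_j\le\ell_j$ for $j\ge0$;*

*(b) $h_j(t)+|q_j(t)-2^{-j}|\le C2^{-j}t/T_j$ for $j\ge0$;*

*(c) $h_j^2\ge(K/r)\,\ell_j^2$ for $j\geq-2$ and $t\ge\tau_j$.*

*Proof.* System (6) is locally well posed in $\ell^\infty$. It preserves the inequalities $q_j>0$ and $h_j\ge0$, so each $q_j$ is nonincreasing. It also preserves the relations
$$
h_j^2=2q_{j+1}^2+8q_{j+2}^2-q_j^2\qquad(j\ge-2), \tag{8}
$$
which hold at $t=0$. Hence $q_j\le2^{-j}$ and $h_j\le4\cdot2^{-j}$. The solution is therefore global, and (b) follows from (6).

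Suppose that $q_j\le1.01\,\ell_j$ for all $j$ on an interval $[0,T]$. We prove (a) and (c) on this interval. This suffices by continuity, since on a bounded interval $\ell_j=2^{-j}$ for all but finitely many $j$.

*Lower bound for $q_j$.* By (8) we have $h_j\le4\ell_j$. Therefore
$$
\frac d{dt}q_j^{2-r}=(r-2)G_j\le Cr\,\ell_j^{11}.
$$
By (7), $q_j^{2-r}\le Cr\,\ell_j^{2-r}$. Hence $q_j\ge0.99\,\ell_j$ for large $r$.

*Lower bound for $h_j$ at late times.* We claim that
$$
h_j\ge\ell/3\qquad\text{whenever }\ell\le0.9\cdot2^{-j}. \tag{9}
$$
For $j\ge0$ the condition implies $2\ell_{j+1}^2+8\ell_{j+2}^2\ge\ell^2/0.81$. Then (8) gives $h_j^2\ge(0.99^2/0.81-1.01^2)\ell^2\ge\ell^2/9$. For $j<0$ we use $h_j^2\ge2q_0^2$. This proves (9). In particular, if $j\ge0$ and $t\ge T_j/r$, then $h_{j-1},h_{j-2}\ge\ell_j/3$.

*Proof of (c).* For $j<0$, (c) follows from (9). For $j\ge0$, put $\Delta_j=4^{-j}-q_j^2$. This function is nondecreasing, and
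$$
h_j^2=\Delta_j-2\Delta_{j+1}-8\Delta_{j+2}.
$$
Take $K'=8\cdot3^{10}e^{2K}\sqrt K$, and take $r$ so large that $\tau_j\le T_j/2$.

Suppose that $\tau_j\le T$ and $\Delta_j(\tau_j)<(2K/r)4^{-j}$. On $[\tau_j/2,\tau_j]$ we then have $q_j^r\ge e^{-2K}2^{-jr}$, and so
$$
\dot h_j\ge(3^{-10}e^{-2K}-C2^{-r})\,2^{-j}/T_j .
$$
For large $r$ this gives $h_j(\tau_j)^2\ge(4K/r)4^{-j}$, which contradicts $h_j^2\le\Delta_j$. Hence $\Delta_j\ge(2K/r)4^{-j}$ for $t\ge\tau_j$.

If $\ell(t)\ge0.9\cdot2^{-j}$, then $t/T_{j+1}\le1.8^{-r}$. By (b), $\Delta_{j+1}+\Delta_{j+2}\le C\,1.8^{-r}4^{-j}$, and (c) follows. If $\ell(t)\le0.9\cdot2^{-j}$, then (c) follows from (9).

*Upper bound for $q_j$.* Only $t\ge T_j$ needs to be considered. On $[t/2,t]$ we have $G_j\ge C^{-1}r^{-1/2}\ell(t)^{11}$. Therefore
$$
q_j(t)^{2-r}\ge C^{-1}\sqrt r\;t\,\ell(t)^{11}\ge\ell(t)^{2-r}
$$
for large $r$, which means $q_j\le\ell_j$. $\square$

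**Corollary 1.** *Put $\tilde\ell=\ell\log(2/\ell)$. For $0<\sigma<2$,*
$$
|b(t)|_1\le C_n\tilde\ell,\qquad\sum_k|k|^\sigma|b_k(t)|\le C_{n,\sigma}\,\ell^{1-\sigma},\qquad\|b(t)\|_{H^\sigma}\ge C_n^{-1}\ell^{1-\sigma}. \tag{10}
$$

*Proof.* The first bound follows from (a).

For the second, we bound the carriers by $h_j\le4\ell$ when $2^j\ell\le1$. When $2^j\ell>1$, (b) gives $h_j\le C2^{-j}(2^j\ell)^{1-n}$. For the reservoirs, choose $\sigma/2<\sigma'<\min(1,\sigma)$. Their contribution is at most a constant times $\sum_j2^{j\sigma'}\ell_j$, which is $O(\ell^{1-\sigma'})$.

For the third, apply (c) to the largest $j$ with $\tau_j\le t$. For this $j$ we have $2^{-j}\asymp\ell(t)$. $\square$

## 5. Proof of Theorem 1

### 5.1. Description of the argument

We look for a solution $z=b+\xi$ of (4). Up to logarithms, the remainder in (4) has size $\ell^2/t$. We therefore want to solve the linearized equation with $\xi$ of size about $\ell^2$.

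- Outside $\Lambda$, the linearized flow is unitary. We integrate from $t=+\infty$.
- On $\Lambda$, the linearized equation splits into real and imaginary parts. For the real part, we make the linearized first integrals vanish at $t=+\infty$. One unknown per generation remains, and it is damped in forward time.
- When $n$ is large, the remaining unknowns of different generations are weakly coupled. This gives the main estimate, Lemma 3.
- The imaginary part solves the adjoint of the real equation. We treat it by duality.

### 5.2. The linearized equation on $\Lambda$

At the real point $b(t)$, the linearization of (5) has the form $\dot\xi=A_1\xi+A_2\bar\xi$. Here $A_1$ is real antisymmetric, because $\bar{\mathcal K}=-\mathcal K$, and $A_2$ is real symmetric. Put $L=A_1+A_2$. The real part of $\xi$ evolves by $L$, and the imaginary part evolves by $-L^{\mathsf T}$. The matrix $L(t)$ is banded, and it is bounded and norm continuous on $\ell^1$ and $\ell^\infty$.

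For real $\xi$, let $x_j$ and $a_{j,i}$ be the variations of $h_j$ and $q_{j,i}$. Let $a_j=\frac1r\sum_ia_{j,i}$, with $a_{-1}=a_{-2}=0$. For each $k\in\Lambda$ define a linear form $\mu_k(t)$ by
$$
\mu_{k_j}\cdot\xi=h_jx_j+q_ja_j-2q_{j+1}a_{j+1}-8q_{j+2}a_{j+2},\qquad\mu_{p_{j,i}}\cdot\xi=q_j(a_{j,i}-a_j).
$$
Put $I_j=\frac1r\sum_i|q_{j,i}|^2$. These forms are half the differentials of
$$
|h_j|^2+I_j-2I_{j+1}-8I_{j+2}\qquad\text{and}\qquad|q_{j,i}|^2-I_j,
$$
which are first integrals of (5). Hence
$$
\dot\xi=L\xi+g\quad\Longrightarrow\quad\frac d{dt}(\mu_k\cdot\xi)=\mu_k\cdot g. \tag{11}
$$
If $k$ has generation $j$, then $|\mu_k|_1\le C\ell_j$.

**Lemma 3.** *There is $n_0$ such that the following holds for even $n\ge n_0$. Let $-1\le\kappa\le2$ and $t_0\ge0$. Let $\xi\in C^1([t_0,\infty),\ell^\infty)$ be a real solution of $\dot\xi=L\xi+g$. Assume that, for all $t\ge t_0$ and all $k\in\Lambda$, with $j$ the generation of $k$:*

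*(H1) $|\xi(t_0)|_\infty\le\ell(t_0)^\kappa$ and $|g(t)|_\infty\le\ell(t)^{\kappa+n-1}$;*

*(H2) $|\mu_k(t)\cdot\xi(t)|\le\ell_j(t)\,\ell(t)^\kappa$;*

*(H3) $\big|\xi_k(t_0)+\int_{t_0}^tg_k\big|\le\ell(t)^\kappa$ if $t\le\tau_j$.*

*Then $|\xi(t)|_\infty\le C_n\ell(t)^\kappa$ for all $t\ge t_0$.*

*Proof.* The variables $(x_j,a_j)$ solve the linearization of (6), with forcing terms $g_{k_j}$ and $\hat g_j=\frac1r\sum_ig_{p_{j,i}}$. In particular,
$$
\dot a_j=-(r-1)G_jq_j^{r-2}a_j-q_j^{r-1}\,\delta G_j+\hat g_j, \tag{12}
$$
where
$$
\delta G_j=h_{j-1}^2h_{j-2}^8x_j+2h_jh_{j-1}h_{j-2}^8x_{j-1}+8h_jh_{j-1}^2h_{j-2}^7x_{j-2}.
$$
Fix $T>t_0$, and set
$$
U_j=\sqrt r\,|x_j|+r|a_j|,\qquad S=\sup_{j}\ \sup_{t_0\le t\le T}\ \ell(t)^{-\kappa}U_j(t)<\infty .
$$
We bound $S$ independently of $T$. The constant $K$ of Proposition 2 is chosen at the end.

**1. Before $\tau_j$.** Let $j\ge0$ and $t_0\le t\le\tau_j$. By (b), $h_j\le C_K2^{-j}/\sqrt r$. The variations of the last two terms of $\dot h_j$ in (6) are at most $C2^{-r}S\ell^\kappa/T_j$, since $q_{j+1},q_{j+2}\le2^{-j-1}$. Therefore
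$$
\begin{aligned}
|\dot x_j-g_{k_j}|&\le\frac C{T_j}\Big(r|a_j|+|x_{j-1}|+|x_{j-2}|+2^{-r}S\ell^\kappa\Big),\\
|\dot a_j-\hat g_j|&\le\frac{C_K}{T_j}\Big(\sqrt r\,|a_j|+|x_j|+\frac{|x_{j-1}|+|x_{j-2}|}{\sqrt r}\Big).
\end{aligned}
$$
Together with (H3), this gives
$$
U_j(t)\le2r\,\ell(t)^\kappa+\frac{C_K}{T_j}\int_{t_0}^t\big(\sqrt r\,U_j+S\ell^\kappa\big).
$$
Since $\sqrt r\,\tau_j/T_j=K'$, Gronwall's inequality and (7) yield
$$
U_j(t)\le C_K\big(r+S/\sqrt r\big)\,\ell(t)^\kappa. \tag{13}
$$

**2. After $\tau_j$: the carriers.** Let $j\ge-2$ and $t\ge t_1:=\max(t_0,\tau_j)$. By (H2) and (a),
$$
h_j|x_j|\le(1+11S/r)\,\ell_j\ell^\kappa .
$$
By (c), it follows that
$$
\sqrt r\,|x_j|\le\Big(r+\frac{11S}{\sqrt K}\Big)\ell^\kappa,\qquad\frac{|x_j|}{h_j}\le\Big(r+\frac{11S}K\Big)\frac{\ell^\kappa}{\ell_j}. \tag{14}
$$

**3. After $\tau_j$: the reservoirs.** Let $j\ge0$ and $t\ge t_1$. For large $r$ we have $q_j\le\ell\le2q_j$. Since $\tau_{j-2}\le\tau_{j-1}\le\tau_j$, the bounds (14) also hold for $j-1$ and $j-2$. Using $G_j/q_j=-\dot q_jq_j^{-r}$, we get
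$$
|\delta G_j|\le C(r+S/K)\,(-\dot q_j)\,q_j^{\kappa-r}.
$$
Equation (12) can be written as
$$
\frac d{dt}\big(q_j^{1-r}a_j\big)=-\delta G_j+q_j^{1-r}\hat g_j .
$$
Integrate from $t_1$ to $t$ and multiply by $rq_j(t)^{r-1}$. There are three contributions.

- The initial term is at most $C_K(r+S/\sqrt r)\ell(t)^\kappa$. This follows from (13) or (H1), because $(q_j(t)/q_j(t_1))^{r-1}\le(q_j(t)/q_j(t_1))^\kappa$.
- The term $\delta G_j$ gives at most $C(r+S/K)\ell(t)^\kappa$, because integrating $-\dot q_jq_j^{\kappa-r}$ produces the factor $1/(r-1-\kappa)$.
- The forcing gives at most $C_n\ell(t)^{r-1}\int_0^t\ell^{\kappa+10}\le C_n\ell(t)^\kappa$, by (7).

**4. Conclusion.** Altogether,
$$
S\le C_n+\Big(\frac C{\sqrt K}+\frac{C_K}{\sqrt r}\Big)S .
$$
Choose first $K$ and then $n_0$ so that the bracket is at most $1/2$. Then $S\le2C_n$. Finally, (H2) and (a) give $|a_{j,i}-a_j|\le2\ell^\kappa$. $\square$

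We now fix an even $n\ge n_0$. Constants may depend on $n$ and on the exponents.

**Proposition 3.** *Let $1<\kappa\le2$. Let $g:[0,\infty)\to\ell^1(\Lambda,\mathbb C)$ be continuous, with $|g|_1\le\ell^{\kappa+n-1}$. Then $\dot\xi=D\mathcal N(b)\xi+g$ has a solution supported in $\Lambda$, depending $\mathbb R$-linearly on $g$, such that $|\xi|_\infty\le C\ell^\kappa$.*

*Proof.* **Imaginary part.** Let $\Phi(t,t_0)$ be the propagator of $\dot\xi=L\xi$. Apply Lemma 3 with $g=0$ and exponent $-1$. Hypothesis (H3) holds because $1/\ell$ is nondecreasing. Hypothesis (H2) holds up to a constant by (11), because $\ell_j/\ell$ is nondecreasing. We obtain
$$
\|\Phi(t,t_0)\|_{\ell^\infty\to\ell^\infty}\le C\,\ell(t_0)/\ell(t)\qquad(t\ge t_0).
$$
The transpose has the same bound on $\ell^1$. Hence
$$
y(t)=-\int_t^\infty\Phi(t',t)^{\mathsf T}\operatorname{Im}g(t')\,dt'
$$
solves $\dot y=-L^{\mathsf T}y+\operatorname{Im}g$. Since $\kappa>1$, (7) gives $|y|_1\le C\ell^\kappa$.

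**Real part.** Assume that $g$ is real, and put
$$
\omega_k=-\int_0^\infty(\mu_k(t)-\mu_k(0))\cdot g(t)\,dt .
$$
If $k$ has generation $j\ge0$, then (a) and (b) give $|\mu_k(t)-\mu_k(0)|_1\le C2^{-j}\min(1,t/T_j)$. By (7), $|\omega_k|\le C2^{-j(1+\kappa)}$. This bound is trivially true for $j<0$.

We construct $\xi^\circ$ such that $\mu_k(0)\cdot\xi^\circ=\omega_k$ for all $k$. For $j\ge0$, take $x_j^\circ=0$ and $a_j^\circ=2^jd_j$, where
$$
d_j=2d_{j+1}+8d_{j+2}+\omega_{k_j}.
$$
This equation is solved by contraction in the norm $\sup_j2^{j(1+\kappa)}|d_j|$, since $2\cdot2^{-1-\kappa}+8\cdot4^{-1-\kappa}<1$. Next take $a^\circ_{j,i}=a_j^\circ+2^j\omega_{p_{j,i}}$, which is consistent because $\sum_i\omega_{p_{j,i}}=0$. The two remaining equations determine $x^\circ_{-1}$ and $x^\circ_{-2}$. In generation $j$ we have $|\xi_k^\circ|\le C2^{-j\kappa}$.

Let $\xi$ solve $\dot\xi=L\xi+g$ with $\xi(0)=\xi^\circ-\int_0^\infty g$. By (11),
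$$
\mu_k(t)\cdot\xi(t)=-\int_t^\infty\mu_k\cdot g,\qquad\text{while}\qquad\xi_k(0)+\int_0^tg_k=\xi_k^\circ-\int_t^\infty g_k .
$$
For $j\geq0$ and $t\le\tau_j$ we have $2^{-j}\le\ell(t)$. So (H1)–(H3) hold up to a constant with $t_0=0$, and Lemma 3 applies. $\square$

### 5.3. The full linearized equation

Fix $0<\delta\le1/20$ such that $s(1+\delta)<2-3\delta$. Put $N(t)=\ell(t)^{-1-\delta}$. We write $W_t$, $\|\cdot\|_t$ and $[\cdot]_t$ for the objects of Section 2 with $N=N(t)$.

**Proposition 4.** *Let $g\in C([0,\infty),H^s)$ have mean zero and satisfy $\|g(t)\|_t\le\ell^{n+1-\delta}$. Then $\dot\xi=D\mathcal N(b)\xi+g$ has a solution $\xi=\mathcal Sg\in C^1([0,\infty),H^s)$ of mean zero, $\mathbb R$-linear in $g$, such that $\|\xi(t)\|_t\le C\ell^{2-3\delta}$.*

*Proof.* The weight $N(t)^sW_t(k)=\max(N(t),|k|)^s$ is nondecreasing in $t$. By (7),
$$
\int_t^\infty N(t')^s\|g(t')\|_{t'}\,dt'\le CN(t)^s\ell(t)^{2-\delta}. \tag{15}
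$$
By Lemma 2, we can treat $\Lambda$ and its complement separately.

**Outside $\Lambda$.** Let $\mathcal B(t)$ be the restriction of $D\mathcal N(b(t))$. It is bounded on $H^s$ and continuous in $t$. With $d=|k-l|/N$, we have
$$
|W_t(k)-W_t(l)|\le2(d+d^s)W_t(l).
$$
Lemma 2, Young's inequality and (10) give
$$
|(W_t\mathcal B-\mathcal BW_t)\zeta|_2\le C\tilde\ell^{\,n-2}\big(N^{-1}+N^{-s}\ell^{1-s}\big)\|\zeta\|_t\le C\ell^{n-1+\delta/2}\|\zeta\|_t .
$$
Now $\mathcal B$ is skew-Hermitian and the weight $N^sW_t$ is nondecreasing. So every solution of $\dot\zeta=\mathcal B\zeta$ satisfies
$$
\frac d{dt}\big(N^s\|\zeta\|_t\big)^2\ge-C\ell^{n-1+\delta/2}\big(N^s\|\zeta\|_t\big)^2 .
$$
The coefficient is integrable on $[0,\infty)$. The propagator $\Psi$ of this equation therefore obeys
$$
N(t)^s\|\Psi(t,t')\zeta\|_t\le CN(t')^s\|\zeta\|_{t'}\qquad(t\le t').
$$
Take $\xi(t)=-\int_t^\infty\Psi(t,t')g(t')\,dt'$. The required bound follows from (15).

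**On $\Lambda$.** Property 1 of Proposition 1 gives $\sum_{k\in\Lambda}W_t(k)^{-2}\le C\log(2/\ell)$. By Cauchy–Schwarz, $|g|_1\le C\ell^{\kappa+n-1}$ with $\kappa=2-2\delta$. Proposition 3 gives a solution with $|\xi|_\infty\le C\ell^\kappa$.

The generations with $2^j\ell(t)\le1$ contain $O(\log(2/\ell))$ modes, and $W_t\le C$ on them. They contribute at most $C\ell^{2-3\delta}$ to $\|\xi\|_t$.

Now let $k$ have generation $j$ with $2^j\ell(t)>1$, so that $t<T_j$. The $k$-th row of $D\mathcal N(b)$ is $O(1/T_j)$. Integrating back from $T_j$ and using (7), we get
$$
|\xi_k(t)|\le C2^{-j\kappa}+\int_t^\infty|g_k| .
$$
Since $W_t(k)\le C(2^j\ell)^s$ and $\kappa>s$, the first term contributes at most $C\ell^\kappa$ to $\|\xi\|_t$. The second contributes at most $C\ell^{2-\delta}$, by Minkowski's inequality and (15).

On bounded time intervals, these bounds dominate $\xi$ by a fixed element of $H^s$. Hence $\xi$ is continuous in $H^s$, and it is $C^1$ by the equation. $\square$

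### 5.4. End of the proof

Let $\mathcal X$ be the Banach space of $\xi\in C([0,\infty),H^s)$ of mean zero such that
$$
\|\xi\|_{\mathcal X}=\sup_t\ \ell(t)^{3\delta-2}\|\xi(t)\|_t<\infty .
$$
The function $z=b+\xi$ solves (4) if $\xi=\mathcal S\mathcal G(\xi)$, where
$$
\mathcal G(\xi)=\big(\mathcal N(b+\xi)-\mathcal N(b)-D\mathcal N(b)\xi\big)+\varepsilon^{-n}\mathcal R\big(\varepsilon^{1-n}t,\varepsilon(b+\xi)\big).
$$
By (2), (10) and the bound $\delta\le1/20$,
$$
[b]_t+\|b\|_t\le C\tilde\ell,\qquad[\xi]_t\le C\ell^{\frac32-\frac72\delta}\|\xi\|_{\mathcal X}\le C\ell^{1+3\delta}\|\xi\|_{\mathcal X}.
$$
Let $\varepsilon$ be small, and let $\xi,\xi'$ lie in the ball of radius $\eta\le1$ of $\mathcal X$. Then (3) gives
$$
\|\mathcal G(0)\|_t\le C\varepsilon\tilde\ell^{\,n+1}\le C\varepsilon\,\ell^{n+1-\delta}
$$
and
$$
\|\mathcal G(\xi)-\mathcal G(\xi')\|_t\le C\big(\eta\,\tilde\ell^{\,n-2}\ell^{1+3\delta}+\varepsilon\tilde\ell^{\,n}\big)\|\xi-\xi'\|_t\le C(\eta+\varepsilon)\,\ell^{n+1-\delta}\|\xi-\xi'\|_{\mathcal X}.
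$$
By Proposition 4, $\mathcal S\mathcal G$ is a contraction of a ball of radius $O(\varepsilon)$. Let $\xi$ be its fixed point, and let $w$ be given by Lemma 1.

By (3), $\|Y(\cdot,\varepsilon z)\|_t\le C\varepsilon^n\tilde\ell^{\,n}$. Therefore
$$
\|\gamma\varepsilon\xi+Y(\cdot,\varepsilon z)\|_t\le C\varepsilon^2\ell^{2-3\delta}.
$$
For $0\le\sigma\le s$ we have $\|\cdot\|_{H^\sigma}\le CN^\sigma\|\cdot\|_t$, and $N^\sigma\ell^{2-3\delta}\le\ell^{3/2-\sigma}$. This proves Theorem 1, and with it Theorems A and B. $\square$

## 6. Construction of the frequencies

This section proves Proposition 1 and is independent of Sections 4 and 5. We choose the frequencies at random among the solutions of $P(R_j)=E(R_j)=0$. Three classical facts are used.

- An odd $m\geq1$ has at least $8m$ representations as a sum of four squares (Jacobi).
- For every $\eta>0$, an integer $m\ge0$ has $O_\eta((1+m)^\eta)$ representations as $x^2+3y^2$.
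- Suppose that a subset of $H$ consecutive integers omits $\omega(p)<p$ residue classes modulo each prime $p\le\sqrt H$. Then it has at most $2H/\sum_{p\le\sqrt H}\frac{\omega(p)}{p-\omega(p)}$ elements. This is the large sieve, see [IK, Chapter 7].

**Lemma 4.** *Let $\psi(x)=c_2x^2+c_1x+c_0$ have integer coefficients. Suppose that $\Delta=c_1^2-4c_2c_0\ne0$ and $\log|\Delta|\le H^{1/4}$. Then $\psi(x)$ is a perfect square for at most $CH^{2/3}$ of any $H$ consecutive integers $x$.*

*Proof.* Let $p\ge5$ be a prime not dividing $\Delta$. Then $\psi$ has at most two roots modulo $p$, and the sum of the Legendre symbols of its values has modulus at most one. So $\psi(x)$ is a non-residue for at least $(p-3)/2$ classes. For large $H$ there are at least $C^{-1}\sqrt H/\log H$ such primes below $\sqrt H$. The large sieve concludes. $\square$

*Proof of Proposition 1.* Let $J$ be a large integer. The constants below depend on $n$ but not on $J$. Put
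$$
H_j=(J+j)^{6n+12},\qquad M_j=(2^{J+j}H_j)^{1/2}.
$$

**1. The carriers.** Choose independent $D_j$, $j\ge-2$, uniformly among the integers of $(H_j,2H_j]$. Put $k_j=(-1)^j(2^{J+j}-D_j)$. For $j\ge0$,
$$
\begin{aligned}
P_j&:=k_j-2k_{j-1}-8k_{j-2}=O(H_j),\\
E_j&:=k_j^2-2k_{j-1}^2-8k_{j-2}^2=2^{J+j+1}(D_{j-1}+2D_{j-2}-D_j)+O(H_j^2).
\end{aligned}
$$
For large $J$ we have $H_{j-2}\ge0.9H_j$, and hence $M_j^2\le E_j\le11M_j^2$. Also $P_j\equiv E_j\pmod 2$.

**2. The reservoirs.** Let $\Sigma_j$ be the set of $p\in\mathbb Z^r$ with $\sum p_i=P_j$ and $\sum p_i^2=E_j$. We claim that
$$
|\Sigma_j|\ge C^{-1}M_j^{r-3}. \tag{16}
$$
Let $o\in\{0,1,2,3\}$ satisfy $o\equiv E_j-2\pmod4$. Choose integers $p_1,\dots,p_{r-9}$ and $y_1,\dots,y_4$ of modulus at most $M_j/(10r)$, with $p_1,\dots,p_o$ odd and all the others even. Define $p_{r-8}$ by
$$
\sum_{i\le r-8}p_i+2\sum_{a\le4}y_a=P_j .
$$
Then $p_{r-8}$ is even. The integer
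$$
m=\frac12\Big(E_j-\sum_{i\le r-8}p_i^2-2\sum_{a\le4}y_a^2\Big)
$$
is therefore odd, and it is at least $M_j^2/4$. Each representation $m=x_1^2+\dots+x_4^2$ gives a point of $\Sigma_j$ whose last eight coordinates are $y_a\pm x_a$. There are at least $C^{-1}M_j^{r-5}$ initial choices, so (16) follows from Jacobi's theorem.

Given the carriers, choose $(p_{j,i})_i$ uniformly in $\Sigma_j$, independently for different $j$. Property 2 then holds, and so do the bounds of property 1 other than the lower bound on $|p_{j,i}|$.

If $r-3$ coordinates of a point of $\Sigma_j$ are fixed, there are at most $CM_j^{1/6}$ possibilities for the other three. Indeed,
$$
3(x-y)^2+(x+y-2z)^2=6(x^2+y^2+z^2)-2(x+y+z)^2 .
$$
Together with (16), this gives:

$(\mathcal U)$ *Given the carriers and the other generations, the law of any $r-3$ of the $p_{j,i}$ is at most $CM_j^{1/6}$ times the uniform law on the integer points of $[-4M_j,4M_j]^{r-3}$.*

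**3. Reduced vectors.** Until the frequencies are known to be distinct, we regard $\nu$ as indexed by their labels. Call $\nu$ *reduced* if $|\nu|_1\le2n+2$ and, in each generation $j\geq0$, at least three of its reservoir coordinates vanish.

Every $\nu$ with $|\nu|_1\le n+1$ is congruent modulo $\Gamma$ to a reduced vector. Indeed, at most one generation $j$ can have $r-2$ or more nonzero reservoir coordinates. At most $13$ of these have modulus at least $2$. So three of them equal $1$, or three of them equal $-1$. Then $\nu-R_j$ or $\nu+R_j$ is reduced.

**4. The bad events.** Order the labels as
$$
k_{-2},\ k_{-1},\ k_0,\ p_{0,1},\dots,p_{0,r},\ k_1,\ p_{1,1},\dots
$$
Write a nonzero reduced vector as $\nu=ae_\lambda+\nu'$, where $\lambda$ is the last label in its support and $\nu'$ is supported on earlier labels. Then $\nu'$ is reduced. Put $P'=P(\nu')$ and $E'=E(\nu')$, and let $x_\lambda$ be the frequency with label $\lambda$. For integers $|d|\le2n+4$, consider
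$$
\varphi_d(x)=(ax+P')^2-d(ax^2+E'),\qquad\psi(x)=2(ax^2+E')-(ax+P')^2 .
$$
The discriminant of $\psi$ is
$$
\Delta=8a\big(P'^2-(2-a)E'\big).
$$
Say that $\nu$ is *bad* if either

- some $\varphi_d$ is a nonzero polynomial that vanishes at $x_\lambda$, or
- $\Delta\ne0$ and $\psi(x_\lambda)$ is a perfect square.

Let $j$ be the generation of $\lambda$. We have $|\Delta|\le C4^{J+j}$, so Lemma 4 applies to intervals of length at least $H_j$.

If $\lambda$ is a carrier, then $x_\lambda$ is independent of $P'$ and $E'$. Hence $\nu$ is bad with probability at most $CH_j^{-1/3}$. If $\lambda$ is a reservoir, we use $(\mathcal U)$, which applies because $\nu$ is reduced. Counting the bad values of $x_\lambda$ with the other coordinates fixed gives a probability at most $CM_j^{1/6-1/3}\le CH_j^{-1/3}$.

By $(\mathcal U)$, the event $|p_{j,i}|<2^{j/4}$ also has probability at most $CH_j^{-1/3}$. There are at most $C(j+3)^{2n+2}$ reduced vectors whose last label has generation $j$. The total probability of all these events is therefore at most
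$$
C\sum_{j\ge-2}(j+3)^{2n+2}(J+j)^{-2n-4}\le C/J .
$$
Fix $J$ large, and fix a choice of frequencies for which none of the events occurs. Property 1 now holds.

**5. Conclusion.** Let $\nu\ne0$ be reduced. Since $\varphi_0$ is a nonzero polynomial, $P(\nu)\ne0$. Applied to $e_\lambda$ and $e_\lambda-e_{\lambda'}$, this shows that the frequencies are nonzero and distinct. Together with step 3, it also proves property 3.

Next we have, for reduced $\nu\neq0$ and $|d|\le2n+4$,
$$
P(\nu)^2=dE(\nu)\quad\Longrightarrow\quad\nu=de_\lambda. \tag{17}
$$
Indeed, $\varphi_d$ must then vanish identically. This forces $a=d$ and $P'=0$, and hence $\nu'=0$.

Finally, let $\nu,l,l'$ be as in property 4. By step 3 we may replace $\nu$ by a reduced vector. If $\nu=0$, then $l=l'=0$. Otherwise $\psi(x_\lambda)=(l-l')^2$, so $\Delta=0$. By (17) applied to $\nu'$, either $\nu'=0$ or $\nu'=(2-a)e_{\lambda'}$. Put $x=x_\lambda$. Put $y=0$ in the first case and $y=x_{\lambda'}$ in the second. Then $x\ne y$ and
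$$
l+l'=ax+(2-a)y,\qquad(l-l')^2=a(2-a)(x-y)^2 .
$$
It follows that $a\in\{1,2\}$. Thus $\{l,l'\}=\{x,y\}$ or $l=l'=x$, which proves property 4. $\square$
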